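\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{polya}{The P\'olya--Carlson theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{nremark}{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\sA}{\mathcal A}\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}\newcommand{\sN}{\mathcal N}
\newcommand{\fH}{\mathfrak H}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fa}{\mathfrak a}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr\,deg}

\begin{document}
\title{What Nesterenko's method can see in the mirror}
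\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every differentially algebraic series $f(q)$ with integer coefficients of polynomial growth satisfies modular equations: for each root of unity $\zeta$, the series $f(\zeta q)$ is algebraic over the differential field generated by $f$. Nothing is assumed about the differential equation. We then take the mirror map of an arbitrary linear differential equation and show that, unless this map is modular, every such series algebraic over $q$ and the solutions is a rational function. For Fuchsian equations, every such series is algebraic over $\C(q,E_2,E_4,E_6)$. This answers a question of Zudilin on the quintic, and settles for one-parameter mirror maps the Zudilin--Fonseca problem of finding non-modular applications of Nesterenko's method.
\end{abstract}
\maketitle

Nesterenko's theorem \cite{Ne} on the values of $q$ and the Eisenstein series $E_2,E_4,E_6$ has a curious feature: modular transformations play no part in its proof. The proof uses an algebraic differential system, a multiplicity estimate derived from it, and the fact that the Taylor coefficients are integers of polynomial growth. Any other functions with these properties would give a new theorem on algebraic independence.

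Zudilin \cite{Z} pointed out that all known examples are modular and proposed mirror symmetry as a source of new ones. He determined the transcendence degree of the differential field of the quintic Yukawa coupling, and asked in his closing remarks for generators of this field with integer coefficients of polynomial growth. Fonseca \cite{F} extended Nesterenko's method to functions of moderate growth in the sense of Nevanlinna theory and asked whether it has any application not contained in \cite{Ne}. He noted that a negative answer would be as remarkable as a new example, since it would have to extract modularity from hypotheses that do not mention it.

Earlier characterizations of modularity start from a group or a geometric family. Doran \cite{Do} gave criteria for the mirror maps of families of elliptic curves and K3 surfaces to be modular. Movasati and Shokri \cite{MS} studied integrality for triangle groups. Calegari, Dimitrov and Tang \cite{CDT} proved that a modular form with integer coefficients for a finite index subgroup of $\SL_2(\Z)$ is a congruence form.

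Our aim is to obtain the group from integrality and growth. In Sections 1--3 we show that these two conditions force a solution of an arbitrary algebraic differential equation to satisfy modular equations (Theorem~\ref{t1}). In Sections 4 and 5 we use these equations to treat mirror maps of linear differential equations of any order (Theorems~\ref{t2} and~\ref{t3}). For general non-linear systems we obtain the modular equations only, and the classification remains open.

\section{Modular equations as a model}

We put
\[
t=\log q=2\pi i\tau,\qquad \delta=q\frac{d}{dq}=\frac{d}{dt},\qquad \fH=\{\tau:\operatorname{Im}\tau>0\},
\]
and write $k\langle f\rangle=k(f,\delta f,\delta^2f,\dots)$. A series is \emph{differentially algebraic} if it satisfies an algebraic differential equation over $\C(q)$. For $f\in\Q[[q]]$, this means that $\Q\langle f\rangle$ has finite transcendence degree.

Let $J(q)=q^{-1}+744+\dotsb$ be the modular invariant, so that
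\[
\C\langle J\rangle=\C(J,\delta J,\delta^2J)=\C(E_2,E_4,E_6).
\]
A rational translation $\tau\mapsto\tau+r$ conjugates $\SL_2(\Z)$ into a commensurable group. Hence $J(\zeta q)$ is algebraic over $\C(J)$ for each root of unity $\zeta$, and the algebraic closure of $\C\langle J\rangle$ is stable under $q\mapsto\zeta q$. This last property makes sense without any group.

Call $f\in\Z[[q]]$ \emph{admissible} if it is the expansion of a function meromorphic in $|q|<1$ whose Nevanlinna characteristic satisfies
\[
T(\rho,f)=O\bigl((1-\rho)^{-\varepsilon}\bigr)\qquad\text{for every }\varepsilon>0 .
\]
Polynomial growth of the coefficients implies $T(\rho,f)=O(\log\frac1{1-\rho})$, which is the moderate growth of \cite{F}. Either condition therefore makes an integral series admissible. If $f$ is admissible, then so is $\delta f$, by the lemma on the logarithmic derivative \cite[Ch.~2]{H}.

\begin{theorem}\label{t1}
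Let $f=\sum a_kq^k$ be admissible and differentially algebraic. Then $f(\zeta q)$ is algebraic over $\Q\langle f\rangle$ for every root of unity $\zeta$. Equivalently, every section
\[
\sum_{k\equiv a\ (\mathrm{mod}\ m)}a_kq^k
\]
is algebraic over $\Q\langle f\rangle$.
\end{theorem}

As in the Borel--Dwork criterion \cite{Dw}, we balance a $p$-adic gain against an archimedean loss. The gain comes from an observation familiar in the theory of $p$-adic modular forms: taking a section modulo $p^s$ is a $p$-adic function of the operator $\delta$.

\section{A multiplicity estimate}

The sharp estimate of \cite{Ne} assumes the so-called $D$-property. A crude bound without this assumption is enough for us. Its proof uses the classical indicial polynomial of a linearized equation (cf.\ \cite{DL}).

\begin{proposition}\label{p1}
Let $x_1,\dots,x_m\in\C[[q]]$ be differentially algebraic. There is a constant $c$ such that, for $N\ge2$ and every complex polynomial $\Phi$ of degree at most $N$, either $\Phi(x_1,\dots,x_m)=0$ or $\ord\Phi(x_1,\dots,x_m)\le N^c$.
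\end{proposition}

\begin{proof}
By the differential primitive element theorem \cite[Ch.~II]{K}, the $x_i$ generate a differential field $\C(q)\langle y\rangle$, and we may take $y\in\C[[q]]$. Extend $\delta$ to $\C[q,Y_0,Y_1,\dots]$ by $\delta Y_i=Y_{i+1}$, and let $Q(y)$ be the value of $Q$ at $Y_i=\delta^iy$. Let $n$ be minimal such that $P(y)=0$ for an irreducible $P\in\C[q,Y_0,\dots,Y_n]$. Then $(\partial P/\partial Y_n)(y)\ne0$, and the $x_i$ are rational in $q,y,\dots,\delta^ny$. After clearing a common denominator, it suffices to prove the following for $r=n$:
\[
Q\in\C[q,Y_0,\dots,Y_r],\quad \deg Q\le N,\quad Q(y)\ne0
\quad\Longrightarrow\quad \ord Q(y)\le N^{O(1)}.
\]

Attach to each polynomial $A$ the operator $D_A=\sum_i(\partial A/\partial Y_i)(y)\,\delta^i$. Then
\[
D_{AB}=A(y)D_B+B(y)D_A,\qquad D_{\delta A}=\delta\circ D_A .
\]
A non-zero operator $D\in\C[[q]][\delta]$ has the form $q^{v(D)}\ell_D(\delta)+O(q^{v(D)+1})$ with a non-zero polynomial $\ell_D$. We have $\ell_{DD'}(s)=\ell_D(s+v(D'))\ell_{D'}(s)$. If $D$ kills a series of order $k$, then $\ell_D(k)=0$.

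We use induction on $r\le n$, the case $r=-1$ being clear. Suppose that $Q,Q'\in\C[q,Y_0,\dots,Y_r]$ are coprime, of degree $N^{O(1)}$, and that $Q$ involves $Y_r$. Their resultant in $Y_r$ lies in the ideal $(Q,Q')$ and does not vanish at $y$, by minimality of $n$. The induction hypothesis gives
\begin{equation}\label{e1}
\min\{\ord Q(y),\ord Q'(y)\}\le N^{O(1)}.
\end{equation}

We may assume that $Q$ is irreducible and involves $Y_r$. Put $k=\ord Q(y)$ and $S=\partial Q/\partial Y_r$. By \eqref{e1} we may assume that $b=\ord S(y)\le N^{O(1)}$. In particular $v(D_Q)\le b$. For $i\ge1$, the polynomial $\delta^iQ$ has degree at most $N$ and equals $SY_{r+i}$ plus terms in lower variables. Eliminating $Y_n,\dots,Y_{r+1}$ from $P$ in turn, we get
\[
S^aP=Q'+\sum_{i=1}^{n-r}A_i\,\delta^iQ,\qquad Q'\in\C[q,Y_0,\dots,Y_r],
\]
with $a$ and $\deg Q'$ at most $N^{O(1)}$. Thus $\ord Q'(y)\ge k$. If $Q$ does not divide $Q'$, then \eqref{e1} finishes the proof.

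Otherwise $S^aP=\sum_{i\ge0}A_i\delta^iQ$. Put $D=\sum_iA_i(y)\delta^i$. Evaluating and linearizing this identity at $y$ gives
\[
D\bigl(Q(y)\bigr)=0,\qquad DD_Q\equiv S(y)^aD_P\pmod{q^k}.
\]
If $k\le ab+v(D_P)$, we are done. If not, then $D\ne0$, and $\ell_D(s+v(D_Q))\ell_{D_Q}(s)$ is a non-zero constant multiple of $\ell_{D_P}(s)$. Since $\ell_D(k)=0$, the number $k-v(D_Q)$ is a root of the fixed polynomial $\ell_{D_P}$. Hence $k\le b+O(1)$.
\end{proof}

\section{Approximation of sections by derivatives}

\begin{proof}[Proof of Theorem \ref{t1}]
The sections modulo $m$ and the series $f(\zeta q)$ with $\zeta^m=1$ span the same vector space. So the two assertions are equivalent, and every section is again admissible and differentially algebraic. If a section $g$ is algebraic over $\Q\langle f\rangle$, then so is $\Q\langle g\rangle$. By taking sections successively, we reduce to $m=p^s$ with $p$ prime. We may assume that $f$ is not constant.

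Let $n=\trdeg\Q\langle f\rangle$. The series $x_i=\delta^{i-1}f$, $1\le i\le n$, are algebraically independent. Let $S$ be the value at $f$ of $\partial P/\partial Y_n$, where now $P\in\Q[Y_0,\dots,Y_n]$ is the irreducible equation of $f$. The ring $R=\Q[f,\dots,\delta^nf,1/S]$ is $\delta$-stable and has dimension $n$. Let $R_M$ be spanned by the monomials of degree at most $M$ in these generators, and put
\[
\Lambda_M=R_M\cap\Z[[q]].
\]
Then $\delta R_M\subset R_{M+O(1)}$ and $\Lambda_M\Lambda_{M'}\subset\Lambda_{M+M'}$. Elements of $R_M$ are determined by finitely many coefficients, so $\Lambda_M$ is a free $\Z$-module of rank at most $\dim R_M=O(M^n)$.

Let $\chi$ be the indicator function of a residue class modulo $p^s$, and let $g=\sum\chi(k)a_kq^k$. Newton's interpolation formula gives
\[
g=\sum_{i\ge0}(\Delta^i\chi)(0)\binom{\delta}{i}f,\qquad (\Delta\chi)(k)=\chi(k+1)-\chi(k).
\]
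Each $\binom\delta if$ has integer coefficients. On integer-valued functions of period $p^s$ we have $\Delta^{p^s}\equiv0\pmod p$, so $p^{\lfloor i/p^s\rfloor}$ divides $(\Delta^i\chi)(0)$. Collecting terms, we obtain
\begin{equation}\label{e2}
g=\sum_{l\ge0}p^lg_l,\qquad g_l\in\Lambda_{c_1(l+1)},
\end{equation}
for some integer $c_1$. The sum is finite in each coefficient.

Suppose that $g$ is transcendental over $\Q\langle f\rangle$. Consider the $B=(N+1)^{n+1}$ monomials in $x_1,\dots,x_n,g$ of degree at most $N$ in each variable. They are linearly independent. By \eqref{e2}, for every $j\ge N$ they lie in
\[
\Lambda_{nN+c_1(N+j)}+p^j\Z[[q]].
\]
Their integer combinations therefore occupy at most $p^{\,j\cdot c_2j^n}$ classes modulo $p^j$, with $c_2$ independent of $N$ and $j$. Choose
\[
j=\bigl\lfloor(B/2c_2)^{1/n}\bigr\rfloor\asymp N^{1+1/n}.
\]
There are more than $p^{jB/2}$ combinations with integer coefficients in $[0,p^{j/2}]$, so two of them are congruent. Their difference is a non-zero series
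\[
F=aq^k+\dotsb\in p^j\Z[[q]],\qquad a\ne0,
\]
and it is a combination of our monomials with coefficients at most $p^{j/2}$ in absolute value.

By Proposition~\ref{p1}, $k\le N^{c_3}$. Apply Jensen's formula with $\rho=1-N^{-c_3}$:
\begin{align*}
j\log p\le\log|a|&\le k\log\frac1\rho+T(\rho,F)\\
&\le O(1)+\log(Bp^{j/2})+N\Bigl(T(\rho,g)+\sum_iT(\rho,x_i)\Bigr)\\
&\le\frac j2\log p+O(N^{1+c_3\varepsilon}).
\end{align*}
For $c_3\varepsilon<1/n$ and large $N$, this is a contradiction.
\end{proof}

\begin{remark}
As in \cite{F}, one can allow coefficients in the ring of integers $\mathcal O$ of a number field, with each conjugate $\sigma f$ satisfying our growth condition in a disc of radius $R_\sigma$, where $\prod_\sigma R_\sigma=1$. One replaces $\Z[[q]]$ by $\mathcal O[[q]]$ and sums Jensen's inequality over $\sigma$.
\end{remark}

\section{Horizontal forms and the Schwarzian equation}

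Consider a linear differential equation over $\C(z)$, of any order, with solutions $f_0$ and $f_1=f_0\log z+h$, where $f_0,h$ are holomorphic at $z=0$ and $f_0(0)\ne0$. Its \emph{mirror map} $z=z(q)$ is the inverse of $q=\exp(f_1/f_0)$. Thus $t=f_1/f_0$.

Let $\sM$ be the field of functions meromorphic on some half-plane $\operatorname{Im}\tau>y$. It carries the derivation $\delta$, with constants $\C$, and the automorphisms $T_r$ induced by $\tau\mapsto\tau+r$, $r\in\Q$. For a subfield $\sF$, let $\overline\sF$ be its algebraic closure in $\sM$. After substituting $z(q)$, every linear equation over $\C(z)$ has a full set of solutions in $\sM$. We therefore regard its Picard--Vessiot field as a subfield of $\sM$. See \cite{PS} for the differential Galois theory used below.

Let $\Omega=\Omega_{\sM/\C}$ be the module of K\"ahler differentials, and let $\Omega_\sF$ be the $\sM$-span of $d\sF$. Then $x\in\overline\sF$ if and only if $dx\in\Omega_\sF$. The derivation $\delta$ acts on forms as the Lie derivative. We call $\eta$ \emph{horizontal} if $\delta\eta=0$. We recall a standard fact, basic to Ax's method \cite{A}.

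\begin{lemma}\label{l1}
In a differential module over $\sM$, horizontal elements that are linearly independent over $\C$ are linearly independent over $\sM$. Every $\delta$-stable subspace of their span is spanned by $\C$-linear combinations of them.
\end{lemma}

Let $\sL$ be a Picard--Vessiot extension of $\C(z)$ containing $t$, with fundamental matrix $Y$, where $dY/dz=AY$. Let $G$ be the identity component of its Galois group, $\fg$ its Lie algebra, and $\sL^{\rm ab}$ the fixed field of $[G,G]$. The field $\sL^{\rm ab}$ is algebraically closed in $\sL$. The connection form
\[
\omega=Y^{-1}(dY-AY\,dz)=\sum_i\omega^i\xi_i,
\]
where $\xi_i$ is a basis of $\fg$, has components that together with $dz$ are dual to the derivations $\xi_i$ and $d/dz$. For $a\in\fg^*$ we have the Maurer--Cartan equation
\begin{equation}\label{e3}
d\,a(\omega)=-\sum_{i<j}a([\xi_i,\xi_j])\,\omega^i\wedge\omega^j .
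\end{equation}
The $\omega^i$ vanish on $\delta$, so they are horizontal by \eqref{e3}. Together with $dt$ they form a basis of $\Omega_\sL$. The form $a(\omega)$ is closed exactly when $a$ kills $[\fg,\fg]$. In that case it is defined over $\sL^{\rm ab}$, being closed and zero on the derivations of $\sL/\sL^{\rm ab}$.

The next lemma is of Ax--Schanuel type. Its proof follows the approach of \cite{BCFN}.

\begin{lemma}\label{l2}
Let $\sL_i\subset\sM$ be Picard--Vessiot extensions of $\C(z_i)$, $1\le i\le k$. Let $\tilde\omega$ be the direct sum of their connection forms, with values in $\tilde\fg=\bigoplus\fg_i$. Suppose that $z_1,\dots,z_k$ are algebraically independent over a finitely generated $\delta$-stable field $\sK\supset\C$. If $b\in\tilde\fg^*$ and $d\,b(\tilde\omega)$ vanishes in $\bigwedge^2(\Omega/\Omega_\sK)$, then $b$ kills $[\tilde\fg,\tilde\fg]$.
\end{lemma}

\begin{proof}
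Let $\fh\subset\tilde\fg$ be the annihilator of $\{a:a(\tilde\omega)\in\Omega_\sK\}$. Modulo $\Omega_\sK$, the form $\tilde\omega$ takes values in $\fh$, and its components along a basis of $\fh$ are independent by Lemma~\ref{l1}. By \eqref{e3}, every $b$ as in the statement kills $[\fh,\fh]$. This applies to all $b\in\fh^\perp$, so $\fh$ is a subalgebra. It remains to prove that $[\fh,\fh]=[\tilde\fg,\tilde\fg]$.

Realize $\sK\subset\sK\sL_1\dotsm\sL_k$ by a dominant morphism of complex varieties, and let $V$ be a component of a general fibre. On $V$ the $z_i$ are algebraically independent, the fundamental matrices give a block diagonal matrix $U$ of rational functions, and $\tilde\omega$ takes values in $\fh$. Let $\Phi$ be the block diagonal matrix of local holomorphic fundamental solutions evaluated at the $z_i$. The matrix $W=\Phi^{-1}U$ satisfies $W^{-1}dW=\tilde\omega|_V$. Hence $W$ lies locally in one coset of the connected Lie group $H$ with Lie algebra $\fh$.

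So the entries of $\Phi=UW^{-1}$ have transcendence degree over $\C(V)$ at most the dimension of the Zariski closure of $H$. On the other hand, this degree is $\dim\tilde\fg$, because the $i$th block depends only on the coordinate $z_i$. Thus the algebraic hull of $\fh$ is $\tilde\fg$. By Chevalley's theorem \cite[Cor.~7.9]{B}, a linear Lie algebra and its algebraic hull have the same derived algebra.
\end{proof}

For the rest of this section we assume:
\begin{equation}\label{e4}
t\notin\sL^{\rm ab}\quad\text{for every Picard--Vessiot extension $\sL$ of $\C(z)$ containing $t$.}
\end{equation}

\begin{lemma}\label{l3}
For $\lambda\in\C^*$, the function $u=e^{\lambda t}$ is transcendental over every such $\sL$.
\end{lemma}

\begin{proof}
Otherwise $du/u-\lambda\,dt$ lies in $\Omega_\sL$. It is closed, horizontal and zero on $\delta$. By Lemma~\ref{l1} it equals some $a(\omega)$, so it is defined over $\sL^{\rm ab}$. Hence $du/u=\lambda\,dt\ne0$ in the function field of one variable $\sL^{\rm ab}(t,u)/\sL^{\rm ab}$. But the left side has a non-zero residue and the right side has none.
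\end{proof}

\begin{lemma}\label{l4}
Let $\sE,\sK$ be subfields of $\sM$ containing $\C$, and let $u=(u_1,\dots,u_k)$ be elements of $\sK$ algebraically independent over $\sE$. Suppose that $\Omega_\sK=\sum\sM\,du_i+W$, where $W$ is spanned by forms defined over $\sE$. Then $\sK$ is algebraic over the field generated by $u$ and those $b\in\sE$ for which $db\in W$.
\end{lemma}

\begin{proof}
Each $x\in\sK$ satisfies $P(u,x)=0$ with $P$ irreducible over $\sE$. Write $P(u,x)=m_0+\sum_{i\ge1}b_im_i$, where the $m_i$ are distinct monomials and $b_i\ne0$. The $m_i$ with $i\ge1$ are linearly independent over $\sE$, since a relation between them would be a scalar multiple of $P$. Differentiation gives
\[
\sum_{i\ge1}m_i\,db_i\in\Omega_\sK\cap\Omega_\sE=W .
\]
As $W$ is defined over $\sE$, each $db_i$ lies in $W$.
\end{proof}

\begin{proposition}\label{p2}
Let $\sK\subset\overline{\sL(q)}$ be a finitely generated $\delta$-stable field that is a transcendental extension of $\C(t,q)$. Suppose that $T_r\sK\subset\overline\sK$ for all $r\in\Q$. Then $z\in\overline\sK$, and every $T_rz$ is algebraic over $\C(z)$.
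\end{proposition}

\begin{proof}
Put $\theta=dq/q-dt$ and $\fa=\{a\in\fg^*:a(\omega)\in\Omega_\sK\}$. Lemma~\ref{l1}, applied to the forms in $\Omega_\sK$ that vanish on $\delta$, shows that
\begin{equation}\label{e5}
\Omega_\sK=\sM\,dt+\sM\,dq+W,\qquad W=\sum_{a\in\fa}\sM\,a(\omega).
\end{equation}
Suppose that all of $\fa$ kills $[\fg,\fg]$. By \eqref{e4} and Lemma~\ref{l3}, we may apply Lemma~\ref{l4} with $\sE=\sL^{\rm ab}$ and $u=(t,q)$. Since $db\in W$ implies $\delta b=0$, the field $\sK$ would be algebraic over $\C(t,q)$. So we can fix $a\in\fa$ that does not kill $[\fg,\fg]$. Lemma~\ref{l2} with $k=1$ now gives $z\in\overline\sK$.

By hypothesis $\sK$ is also algebraic over $(T_r\sL)(q)$. By Lemma~\ref{l1},
\[
a(\omega)-a'(T_r\omega)=c\,\theta
\]
for some $a'\in\fg^*$ and $c\in\C$. The right side is closed. If $z$ and $T_rz$ were algebraically independent, Lemma~\ref{l2} with $k=2$ and base field $\C$ would show that $a$ kills $[\fg,\fg]$.
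\end{proof}

We next obtain a Schwarzian equation by means of a Godbillon--Vey sequence (see \cite{CL}). We write $\{z,t\}$ for the Schwarzian derivative and $z'=\delta z$.

\begin{proposition}\label{p3}
If $T_rz$ is algebraic over $\C(z)$ for all $r\in\Q$, then so is $\{t,z\}$.
\end{proposition}

\begin{proof}
The form $\alpha=dz/z'$ does not change when $z$ is replaced by a non-constant algebraic function of $z$. Hence all $\alpha_k=\delta^k\alpha$ are invariant under the $T_r$. They lie in the finite-dimensional space $\Omega_\sL$. Let
\[
\alpha_n=c_0\alpha_0+\dots+c_{n-1}\alpha_{n-1}
\]
be the first linear relation between them. By uniqueness, the $c_i$ have all rational periods, so they are constants. Evaluation on $\delta$ gives $c_0=0$. Consequently
\[
\alpha(s):=\sum_{k\ge0}\alpha_k\frac{s^k}{k!}=\sum_{i<n}e_i(s)\alpha_i,
\]
where the $e_i=s^i/i!+O(s^n)$ form a basis of solutions of $e^{(n)}=\sum c_ie^{(i)}$.

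A direct computation gives $d\alpha=\alpha\wedge\alpha_1$. Applying $\exp(s\delta)$, we get
\[
\sum_ie_i\,d\alpha_i=\alpha(s)\wedge\frac{\partial\alpha(s)}{\partial s}
=\sum_{i<j}(e_ie_j'-e_je_i')\,\alpha_i\wedge\alpha_j .
\]
So each $e_ie_j'-e_je_i'$ is again a solution. For $n\ge2$ and $(i,j)=(n-2,n-1)$ it has order exactly $2n-4$ at $s=0$. Thus $2n-4\le n-1$, that is, $n\le3$. If $n=3$, then $e_1e_2'-e_2e_1'=e_2$, and comparing coefficients of $s^3$ gives $c_2/3=c_2/6$. In all cases, therefore, $\alpha_3=\lambda^2\alpha_1$ for some $\lambda\in\C$.

Put $S=\{z,t\}$. Applying $\delta$ repeatedly to $dz=z'\alpha$, we find
\[
dz'=z''\alpha+z'\alpha_1,\qquad dS=(\delta S)\alpha+2S\alpha_1+\alpha_3 .
\]
It follows that the differential of $R=(S+\lambda^2/2)/z'^2$ is proportional to $dz$. So $R$ is algebraic over $\C(z)$. If $\lambda\ne0$, then $\{e^{\lambda t},z\}=-R$. In that case $e^{\lambda t}$ is a ratio of solutions of a linear equation with algebraic coefficients, and so lies in a Picard--Vessiot extension of $\C(z)$. This contradicts Lemma~\ref{l3}. Hence $\lambda=0$ and $\{t,z\}=-R$.
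\end{proof}

\section{Modularity of the mirror map}

Now let $\sL$ be the Picard--Vessiot field of the given equation. Until Theorem~\ref{t2}, we fix an admissible series $g$ that is algebraic over $\sL(q)$ and is not a rational function, and we put
\[
\sK=\C(t,q)\langle g\rangle .
\]
We use the following classical result \cite{P}.

\begin{polya}
If a series in $\Z[[q]]$ is meromorphic in the unit disc and continues meromorphically across an arc of the unit circle, then it is rational.
\end{polya}

It shows that $\sK$ is transcendental over $\C(t,q)$. The field $\sL(q)$ is $\delta$-stable and finitely generated, so $g$ is differentially algebraic. Theorem~\ref{t1} gives $T_r\sK\subset\overline\sK$. To apply Section~4, it remains to check \eqref{e4}.

\begin{lemma}\label{l5}
All analytic continuations of $\tau(z)$ take values in $\fH$, and \eqref{e4} holds.
\end{lemma}

\begin{proof}
The elements of $\sL$ are meromorphic on the universal cover of the $z$-line with the singular points removed. Take an irreducible equation for $g$ with coefficients in $\sL[q]$. Remove from the cover the poles and critical points of $\tau$, the poles of the coefficients, and the zeros of the leading coefficient and of the discriminant. The removed set is closed and countable, so the remaining surface is connected.

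If $\tau$ takes a value outside $\fH$, then, since $\tau$ is an open map, there is a path in this surface from the initial germ to a first point $x$ with $\tau(x)\in\R$. Along the path, $g(e^{2\pi i\tau})$ continues to satisfy the equation. Near $x$ all its roots are holomorphic and $\tau$ is a local coordinate. So $g$ continues across an arc, a contradiction.

If \eqref{e4} failed, $\tau$ would be single-valued on an abelian cover of a punctured algebraic curve. Such a cover has no non-constant bounded harmonic function \cite[Theorem~2]{LS}, whereas $e^{i\tau}$ is bounded.
\end{proof}

\begin{proposition}\label{p4}
The mirror map is algebraic over $\C(J)$.
\end{proposition}

\begin{proof}
By Propositions~\ref{p2} and~\ref{p3}, $\{t,z\}$ is algebraic over $\C(z)$. So there is a punctured algebraic curve $C$ over the $z$-line such that $\tau$ continues to a map $\tilde C\to\fH$ of its universal cover, with finitely generated monodromy group $\Gamma\subset\PSL_2(\C)$. Continuation around $z=0$ shows that $\Gamma$ contains a non-zero integer translation.

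\emph{The group $\Gamma$ is a lattice in $\PSL_2(\R)$.} Let $\sM_0$ be the field of meromorphic functions on $\fH$. Since $z\in\overline\sK$ and $\sK\subset\sM_0$, the function $z$ has a minimal equation
\[
z^d+a_1(\tau)z^{d-1}+\dots+a_d(\tau)=0,\qquad a_i\in\sM_0 .
\]
Thus $z(\tau)$ continues along all paths in $\fH$ avoiding a discrete set, and $\tau(\tilde C)$ is dense in $\fH$. This set is $\Gamma$-invariant, so $\Gamma\subset\PSL_2(\R)$. The equation holds on all of $\tilde C$. By uniqueness of the minimal equation, the $a_i$ are $\Gamma$-invariant. They are not all constant, so $\Gamma$ is discrete. If its covolume were infinite, $\Gamma\backslash\fH$ would carry a non-constant bounded subharmonic function. So would $C$, which is impossible.

\emph{The lattice is arithmetic.} By Picard's theorem the map $C\to\Gamma\backslash\fH$ is algebraic. Hence $z$ and a non-constant automorphic function $\varphi$ for $\Gamma$ are algebraic over each other. By Proposition~\ref{p2}, $\varphi(\tau+r)$ is algebraic over $\C(\varphi)$, so a subgroup of finite index in $\Gamma$ fixes it. The full invariance group of $\varphi$ is discrete, and so contains $\Gamma$ with finite index. Therefore every rational translation commensurates $\Gamma$. By Margulis's theorem \cite[Ch.~IX]{Mar}, a lattice with non-discrete commensurator is arithmetic (compare its use in \cite{CFN}).

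As $\infty$ is a cusp, $\Gamma$ becomes commensurable with $\PSL_2(\Z)$ after conjugation by some $\tau\mapsto a\tau+b$ with $a>0$ and $b\in\R$. The integer translation in $\Gamma$ forces $a\in\Q$. Thus, for some $c\in\C^*$, the functions $z$ and $J(cq)$ are algebraic over each other. Since $t$ is transcendental over $\C((q))$, we get a relation
\begin{equation}\label{e6}
\sum_ib_i(q)J(cq)^i=0,\qquad b_i\in\C[q,g,\delta g,\dots],\quad b_0\ne0 .
\end{equation}

\emph{The number $c$ is a root of unity.} Apply an automorphism $\sigma$ of $\C$ to the coefficients in \eqref{e6}. The $\sigma b_i$ are meromorphic in the unit disc. If $|\sigma c|>1$, then $J(\sigma(c)q)$ has infinitely many zeros in a compact part of this disc. So does $\sigma b_0$, which is absurd. Hence $c$ is algebraic and all its conjugates have modulus at most $1$.

We may now take the $b_i$ in $\Q(c)\otimes\Z[[q]]$. Suppose that $|c|_{\mathfrak p}>1$ at a finite place $\mathfrak p$. The coefficients of $b_i(q/c)$ tend to zero $\mathfrak p$-adically. Replace $q$ by $q/c$ in \eqref{e6}, divide by the largest of these coefficients, and reduce modulo $\mathfrak p$. We get a non-trivial polynomial relation between $q$ and $J(q)$ over a finite field. By Voloch's theorem \cite{V}, no such relation exists. So $c$ is an algebraic integer, and Kronecker's theorem makes it a root of unity. Finally, $J(cq)$ is then algebraic over $\C(J)$.
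\end{proof}

The field $\sL$ may still be much larger than $\C(t)\langle J\rangle$. For example, it may contain Eichler integrals. We show that this does not enlarge the supply of admissible series.

\begin{proposition}\label{p5}
If the linear equation is Fuchsian, then $g$ is algebraic over $\C(q)\langle J\rangle$.
\end{proposition}

\begin{proof}
Let $\sF\subset\sM$ be the union of the Picard--Vessiot fields of all Fuchsian equations over $\C(J)$. Algebraic changes of variable preserve regular singularities, so $\sL\subset\sF$ and $T_r\sF=\sF$. The field $\sB=\sF\cap\overline\sK\cap\sM_0$ contains $\tau$ and $J$, has finite transcendence degree, and is stable under $\delta$ and all $T_r$.

By \eqref{e5} and Lemma~\ref{l4} with $\sE=\sL$ and $u=q$, the field $\sK$ is algebraic over $(\sL\cap\overline\sK)(q)$. The conjugates over $\sM_0$ of an element of $\sL\cap\overline\sK$ are its continuations along loops in $\fH$. They lie in $\sF\cap\overline\sK$, so their symmetric functions lie in $\sB$. Thus $\sK$ is algebraic over $\sB(q)$. We claim that $\trdeg_\C\sB\le4$.

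Choose a finitely generated $\delta$-stable field $\sA\subset\sB$, containing $\C(\tau,J)$, over which $\sB$ is algebraic. It lies in one Fuchsian Picard--Vessiot extension $\sL'$ of $\C(J)$. For a subgroup $\Gamma'$ of finite index in $\SL_2(\Z)$, let $\sA(\Gamma')$ be generated by the functions $h\circ\gamma$ with $h\in\sA$ and $\gamma\in\Gamma'$. These are monodromy conjugates, so $\sA(\Gamma')\subset\sL'$. Choose $\Gamma'$ minimizing $\trdeg\sA(\Gamma')$, and let $\sN$ be the algebraic closure of $\sA(\Gamma')$ in $\sM_0$. Shrinking $\Gamma'$ does not change $\sN$.

Let $u_r$ be the matrix of $\tau\mapsto\tau+r$. For $\gamma\in\Gamma'\cap u_r\Gamma'u_r^{-1}$ and $h\in\sA$ we have $h\circ\gamma\circ u_r=(h\circ u_r)\circ\gamma'$ with $\gamma'\in\Gamma'$. This lies in $\sN$ because $h\circ u_r\in\sB$. So $\sN$ is stable under $\Gamma'$ and all $u_r$. The group they generate contains two distinct conjugates of $\{u_r\}$, so it is $\SL_2(\Q)$. In particular $\sN$ is algebraic over $\sN_0=\sA(\SL_2(\Z))$.

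The field $\sN_0\subset\sL'$ is stable under monodromy. By Schlesinger's density theorem it is a Picard--Vessiot extension of $\C(J)$, and $\SL_2(\Z)$ is Zariski dense in its Galois group $G_0$. The Lie algebra $\fg_0$ of $G_0$ consists of the derivations of $\sN$ over $\C(J)$ that commute with $d/dJ$. This description is unchanged when $J$ is replaced by an algebraic function of $J$. Hence $\SL_2(\Q)$ acts on $\fg_0$, extending the adjoint action of $\SL_2(\Z)$.

Every finite-dimensional complex representation of $\SL_2(\Q)$ is algebraic \cite{St}. Indeed, the image of $u_r$ is conjugate to its fourth power, so its eigenvalues are roots of unity of bounded order. As $u_r=u_{r/m}^m$ for all $m$, the image is unipotent and polynomial in $r$. The same holds for lower triangular unipotents, and a general matrix factors rationally into three triangular unipotents.

So $\operatorname{Ad}G_0$ is an image of $\SL_2(\C)$, and is connected of dimension at most $3$. It follows that $\fg_0=[\fg_0,\fg_0]\oplus\mathfrak z$, where $\dim[\fg_0,\fg_0]\le3$ and $G_0$ acts trivially on $\mathfrak z$. The group $G_0/[G_0^\circ,G_0^\circ]$ has central identity component, so its commutator subgroup is finite by Schur's theorem. Thus $G_0$ has an abelian quotient of dimension $\dim\mathfrak z$. Since $\SL_2(\Z)$ has finite abelianization, $\mathfrak z=0$. Therefore $\trdeg_\C\sN\le4$, which proves the claim.

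The four functions $t,J,\delta J,\delta^2J\in\sB$ are algebraically independent \cite{Mah}. So $g$ is algebraic over $\C(t,q)\langle J\rangle$. We can omit $t$, which is transcendental over $\C((q))$.
\end{proof}

Together, Propositions~\ref{p4} and~\ref{p5} give our second main result.

\begin{theorem}\label{t2}
Let $z(q)$ be the mirror map of a linear differential equation over $\C(z)$, and let $\sL$ be its Picard--Vessiot field. Suppose that an admissible series $g\notin\Q(q)$ is algebraic over $\sL(q)$. Then
\begin{itemize}
\item[(a)] $z(q)$ is algebraic over $\C(J)$;
\item[(b)] if the equation is Fuchsian, $g$ is algebraic over $\C(q,E_2,E_4,E_6)$.
\end{itemize}
\end{theorem}

In particular, Nesterenko's method applied to series in $\Z[[q]]$ obtained in this way from a one-parameter Picard--Fuchs equation never leaves the algebraic closure of the field treated in \cite{Ne}.

\begin{theorem}\label{t3}
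Let $s\ge5$, and let $\sL$ be the Picard--Vessiot field of
\[
\bigl(\delta_z^{s-1}-sz(s\delta_z+1)\dotsm(s\delta_z+s-1)\bigr)y=0,\qquad\delta_z=z\frac d{dz}.
\]
Every admissible series algebraic over $\sL(q)$ is a rational function. In particular, in the differential field generated over $\C(q)$ by the Yukawa coupling of the quintic, the only series with integer coefficients of polynomial growth are rational functions.
\end{theorem}

\begin{proof}
By \cite{BH}, the identity component $G$ of the Galois group is $\mathrm{Sp}_{s-1}$ for odd $s$ and $\mathrm{SO}_{s-1}$ for even $s$. Its Lie algebra is simple of dimension at least $10$. If a non-rational admissible series existed, $z$ would be algebraic over $\C(J)$, so $\{t,z\}$ would be algebraic over $\C(z)$. Then $G$ would act on $t$ through a homomorphism to $\PSL_2(\C)$. This homomorphism would be non-trivial, because $t$ is transcendental over $\C(z)$, and that is impossible. For $s=5$, the Yukawa coupling and its derivatives lie in $\sL$ by \cite[(19)]{Z}.
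\end{proof}

\begin{nremark}
Thus the generators sought in \cite[Remark~2 after Theorem~4]{Z} do not exist. For $s=3$ and $s=4$, the modular form $f_0(z(q))$ is admissible and non-rational, so the bound $s\ge5$ is sharp.
\end{nremark}

\begin{nremark}
The growth hypothesis cannot be dropped from Theorem~\ref{t1}. The quintic mirror map has integer coefficients and is differentially algebraic. Condition \eqref{e4} holds for it because $\mathrm{Sp}_4$ is perfect. If it satisfied the conclusion of Theorem~\ref{t1}, Propositions~\ref{p2} and~\ref{p3} applied to $\C(t,q)\langle z\rangle$ would make $\{t,z\}$ algebraic, which we have just excluded.
\end{nremark}

\begin{nremark}
We expect every admissible differentially algebraic series to be algebraic over $\C(q,E_2,E_4,E_6)$. Theorem~\ref{t1} supplies correspondences of Hecke type on the phase space of any such equation. What is missing in general is a one-dimensional quotient on which they act. For mirror maps, Proposition~\ref{p2} provides it.
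\end{nremark}

\end{document}
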